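# A stability inequality with sharp constant for the Yamabe–Sobolev inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, on the sphere $\mathbb S^n$ with $n\ge3$, the logarithmic Yamabe deficit of a conformal metric is at least the Rényi divergence, of small order, between its volume measure and that of the nearest round metric. The constant $1$ is optimal in every dimension. It is not attained, and it is approached by $K$ equal bubbles for every $K\ge2$. We deduce this from a Fefferman–Phong inequality with sharp constant. The method also determines the classical Bianchi–Egnell constant up to a small numerical factor, and gives a stability inequality with sharp constant for the Gaussian logarithmic Sobolev inequality.

## 1. Introduction

Let $n\ge3$, and let $\sigma$ be the uniform probability measure on $(\mathbb S^n,g_0)$. Unmarked integrals and norms refer to $\sigma$. Put
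$$k=\frac{n-2}{2},\qquad p=\frac{2n}{n-2},\qquad a=\frac{4}{n(n-2)},\qquad \mathcal E[u]=\int a|\nabla u|^2+u^2 .$$
The sharp Sobolev inequality, which is the Yamabe inequality of the sphere, says that
$$\delta(u):=\frac n2\log\frac{\mathcal E[u]}{\|u\|_p^2}\ \ge 0 .$$
For $z\in\mathbb R^{n+1}$ let
$$\langle z\rangle=\sqrt{1+|z|^2},\qquad \ell_z(x)=\langle z\rangle-z\cdot x,\qquad h_z=\ell_z^{-k},\qquad \sigma_z=\ell_z^{-n}\sigma .$$
The metrics $\ell_z^{-2}g_0$ are the unit round metrics conformal to $g_0$, and $\sigma_z$ are their normalized volume measures. The deficit $\delta$ vanishes exactly on the multiples of the *bubbles* $h_z$.

### Previous results

Bianchi and Egnell [3] proved that
$$\mathcal E[u]-\|u\|_p^2\ge c\,\operatorname{dist}(u)^2,\qquad \operatorname{dist}(u)^2:=\inf_{m\in\mathbb R,\,z}\mathcal E[u-mh_z], \tag{1}$$
for some $c>0$. Write $c_{BE}$ for the best constant, and $c^+_{BE}$ for the best constant among $u\ge0$. Engelstein, Neumayer and Spolaor [7] proved an analogue on closed manifolds. Andrade, König, Ratzkin and Wei [2] give conditions under which that constant is attained. They call the exact value of the best stability constant, and the regime that attains it, a "fundamental and wide open question".

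On the sphere, the following is known.

* König [14, 15] showed that $c_{BE}$ is attained and is strictly smaller than
$$U_n:=\min\Big\{\frac4{n+4},\ 2-2^{1-2/n}\Big\}.$$ Both values in this minimum are limits along positive functions, so also $c_{BE}^+\le U_n$.
* Dolbeault, Esteban, Figalli, Frank and Loss [5] proved $c_{BE}\ge c_*/n$ with a small, computable absolute constant $c_*$. They deduced dimension-free stability for the Gaussian logarithmic Sobolev inequality.
* The sharp Aubin inequality of Wei, Yan and Ye [19] implies $c_{BE}\ge 4(1-2^{-2/n})/(n+2)$, which is of order $n^{-2}$.
* Peteranderl, Wei and Wu [18] found the exact constant in the one-dimensional fractional analogue of (1), for orders very close to $1/2$.

Inequality (1) carries no information once $\delta(u)\ge2$. For large deficits one has refined Sobolev inequalities [11, 17] and the Fefferman–Phong inequality [9], with non-sharp dimensional constants. To my knowledge, no global stability inequality for the distance to the bubbles was known with its sharp constant in any dimension $n\ge3$.

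### New results

For probability measures $\mu,\nu$ and $0<\alpha<1$, the Rényi divergence is
$$D_\alpha(\nu\|\mu)=-\frac1{1-\alpha}\log\int (d\nu)^\alpha (d\mu)^{1-\alpha}.$$
For $\alpha\le\frac12$ it is at least $\frac{\alpha}{1-\alpha}\int(\sqrt{d\mu}-\sqrt{d\nu})^2$. Let $\mu_u=|u|^p\sigma/\|u\|_p^p$ be the normalized volume measure of $|u|^{4/(n-2)}g_0$, and set
$$\alpha_n=\Big(\frac{4(n-2)}{15\,n}\Big)^2 .$$
Note that $\alpha_n>1/127$ for all $n\geq 3$, and $\alpha_n\to16/225$.

**Theorem 1 (stability with sharp constant).** *Let $0<\alpha<\alpha_n$. Every nonzero $u\in H^1(\mathbb S^n)$ satisfies*
$$\delta(u)\ \ge\ \inf_z D_\alpha(\sigma_z\|\mu_u). \tag{2}$$
*Equality holds only for multiples of bubbles. For every integer $K\ge2$ there is a sequence of positive functions along which both sides tend to $\log K$. Hence the best constant in (2) is exactly $1$, and it has no optimizer.*

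Thus (2) is a quadratic stability estimate for small deficit, and it remains sharp for arbitrarily large deficit. It follows from a stronger statement.

**Theorem 2 (sharp Fefferman–Phong inequality).** *Let $0\le\alpha\le\alpha_n$ and $t=(1-\alpha)n/2$. For all measurable $V\ge0$ and all $u\in H^1(\mathbb S^n)$,*
$$\int Vu^2\ \le\ \mathcal E[u]\ \sup_z\|V\ell_z^2\|_{L^t(\sigma_z)} . \tag{3}$$
*Equality holds for $u=h_z$, $V=\ell_z^{-2}$.*

By stereographic projection, (3) reads
$$S_n\int_{\mathbb R^n} Vu^2\,dx\le\sup_\rho\Big(\int_{\mathbb R^n} V^t\rho^\alpha\, dx\Big)^{1/t}\int_{\mathbb R^n}|\nabla u|^2dx .$$
Here $S_n$ is the sharp Sobolev constant, and $\rho$ runs over the probability densities proportional to $(\varepsilon^2+|x-x_0|^2)^{-n}$. For $\alpha=0$ this is the sharp Sobolev inequality. For $\alpha>0$ the supremum is a conformally invariant Morrey norm. It is at most $\|V\|_{n/2}$, and it is finite for $V=|x|^{-2}$. So the Lebesgue norm can be replaced by a Morrey norm with no loss in the constant.

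**Theorem 3 (the Bianchi–Egnell constant).** *For all $n\ge3$,*
$$c^+_{BE}\ge\frac{4(n-2)}{(n+2)(5n-4)}>\frac{U_n}{8},\qquad c_{BE}>\frac{U_n}9 .$$
*Moreover $\liminf n\,c_{BE}^+\ge 23/24$ and $\liminf n\,c_{BE}>0.71$ as $n\to\infty$.*

Since $nU_n\to4\log 2$, this determines $c_{BE}^+$ within a factor $3$, and $c_{BE}$ within a factor $4$, in high dimensions. In low dimensions the bound implied by [19] is numerically better.

**Corollary 4.** *Let $\gamma_m$ be the Gaussian measure on $\mathbb R^d$ with mean $m$ and identity covariance, and let $\gamma=\gamma_0$. If $0<\alpha<16/225$, $F\in H^1(\gamma)$ and $\int F^2d\gamma=1$, then*
$$2\int|\nabla F|^2d\gamma-\int F^2\log F^2\,d\gamma\ \ge\ \inf_m D_\alpha(\gamma_m\|F^2\gamma). \tag{4}$$
*The constant $1$ is optimal for every $d$.*

The exact value of $c_{BE}$ remains open, and I do not claim that the range of $\alpha$ is optimal.

### Method

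We first prove a sharp weighted inequality with a subcritical exponent, Proposition 6, by optimizing over both the weight and the function. For a fixed weight, the maximizer defines a measure that satisfies a Sobolev inequality. A Herbst-type argument (see [16]) shows that this measure concentrates so well that it is itself an admissible weight. This identifies the optimal weight, and a second variation completes the proof. We reach the endpoint (3) with a partition of unity chosen by a fixed point theorem.

The use of coordinate functions in the second variation goes back to Hersch [13] and Frank–Lieb [10]. Eigendirections of the second moment matrix are used in this way in [12, 19]. I was also guided by the roles of spectral gaps [8] and of mixtures [6] in Gaussian stability.

## 2. Notation and parameters

Let $P=1-a\Delta$, and let $\mathcal E(\cdot,\cdot)$ be the bilinear form of $\mathcal E$. Put $\omega=1-2/n$. Then
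$$\omega=ak^2,\qquad p-2=an=2/k,\qquad Ph_z=h_z^{p-1}=\ell_z^{-2}h_z,\qquad \mathcal E[h_z]=1 .$$
We identify densities with measures. For a nonnegative function or measure $f$ and $0<s<n$, set
$$M_s(f)=\sup_z\int f\,\ell_z^{-s}.$$
Then $\int f\le M_s(f)$, and $M_s(1)=1$ by Jensen's inequality.

Möbius maps permute the round metrics transitively. If $T^*g_0=J^2g_0$, then
$$\mathcal E[J^k\,u\circ T]=\mathcal E[u],\qquad M_s(J^{n-s}f\circ T)=M_s(f). \tag{5}$$
Since $\frac12\langle z\rangle(1-x\cdot z/|z|)\le\ell_z\le2\langle z\rangle$, we have
$$\int\ell_z^{-m}\le C_{n,m}\langle z\rangle^{-m}\qquad(0<m<n/2). \tag{6}$$

Given $0<\lambda<1$ and $0<s\le k$, define $q,\theta,v,\kappa,\Theta$ by
$$q=2+\frac{2\lambda}k,\qquad \theta=\frac{2(1-\lambda)}{n-s},\qquad \frac1v=\lambda n+\frac{n-2+4\lambda}{n+2},$$
$$\kappa=\frac1{1+q/2+q^2/4},\qquad \Theta=\max_{0\le L\le1}\big(1-(1-\kappa)L\big)\big(\omega+(2-\omega)L\big).$$
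Then $2<q<p$, $0<\theta<1$, and
$$(n-s)\theta+kq=n. \tag{7}$$
Call $(\lambda,s)$ **admissible** if
$$\varepsilon_0:=1-v-\frac{s\,\Theta}{2\lambda k}>0 .$$
Since $\Theta\ge\omega$ and $v\le1/(\lambda n)$, admissibility implies
$$(s+1)v<1. \tag{8}$$

**Lemma 5.** *The following pairs are admissible.*

* (a) $\lambda=1/3$ *and* $s=\omega kq/6$, *for all* $n\ge3$.
* (b) $\lambda=3/5$ *and* $0<s\le k$, *for all* $n\ge3$.
* (c) *Any fixed* $\lambda\in(25/48,1)$ *and* $0<s\le k$, *for large* $n$. *In this case* $\varepsilon_0$ *is bounded below uniformly in* $n$ *and* $s$.

*Proof.* For $\kappa\le\kappa'<1$, the arithmetic–geometric mean inequality gives
$$\Theta\le\frac{(2-\kappa'\omega)^2}{4(1-\kappa')(2-\omega)}.$$
With $\kappa'=1/3$ this becomes
$$\Theta\le\frac{(5n+2)^2}{24n(n+2)}\le\frac{25}{24}. \tag{9}$$
This proves (c), because $v\to0$.

In (a) we have $s/k=\frac13(1-\frac4{3n})$ and $1/v\ge\frac n3+\frac7{15}$. It therefore suffices that
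$$\frac{25}{48}\Big(1-\frac4{3n}\Big)<\frac{5n-8}{5n+7}.$$
This holds for $n=3,4$. For $n\ge5$ the right side is at least $17/32>25/48$.

In (b) we need
$$\Theta<\frac65\cdot\frac{3n^2+6n-8}{3n^2+11n+2}.$$
For $n=3$ take $\kappa'=1/8$: then $\Theta<0.66$, and the right side exceeds $0.71$. For $n=4$ take $\kappa'=1/5$: then $\Theta<0.76$, and the right side exceeds $0.81$. For $n\ge5$, the first bound in (9) reduces the claim to
$$57n^4+53n^3>834n^2+2724n+40.$$
This holds because its right side is at most $56n^4$. ∎

The central step is the following proposition.

**Proposition 6.** *If $(\lambda,s)$ is admissible, then for all measurable $f\ge0$ and all $u\in H^1$,*
$$\int f^\theta|u|^q\le M_s(f)^\theta\,\mathcal E[u]^{q/2}.$$

## 3. Concentration

Fix an admissible $(\lambda,s)$. Call $(u,\nu)$ a **good pair** if $u\in H^1$, $\nu$ is a probability density, and for all smooth $g,\phi$,
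$$\mathcal E(u,gu)=\int g\,d\nu,\qquad \|\phi\|_{L^q(\nu)}^2\le\mathcal E[u\phi]. \tag{10}$$
If $(u,\nu)$ is good and $T$ is a Möbius map, then $(J^k\,u\circ T,\,J^n\,\nu\circ T)$ is good. The identity in (10) gives
$$\mathcal E[u\phi]=\int\phi^2d\nu+a\int u^2|\nabla\phi|^2, \tag{11}$$
$$\int g\,d\nu=a\int g|\nabla u|^2+\int u^2\Big(g-\frac a2\Delta g\Big). \tag{12}$$
Set
$$B(A)=\frac{a(p-1-A)}{p-1+a},\qquad N(u)=\frac{a^2(p-2)}{p-1+a}\int|\nabla u|^2 .$$
The number $v$ from Section 2 is the solution of $(q-2)v=B(v)$.

**Lemma 7.** *Let $(u,\nu)$ be good, and let $y=e\cdot x$ with $|e|=1$. Then*
$$a\int u^2|\nabla y|^2\le B\Big(\int y^2d\nu\Big)-N(u). \tag{13}$$
*Moreover $\operatorname{Var}_\nu(y\circ T)\le v$ for every Möbius map $T$.*

*Proof.* Take $g=p-1-y^2\ge p-2$. Since $\Delta y^2=2-2(n+1)y^2$,
$$g-\frac a2\Delta g=(p-1+a)(1-y^2)=(p-1+a)|\nabla y|^2.$$
So (12) gives (13).

Now expand (10) and (11) to second order at $\phi=1+\varepsilon(y-\int y\,d\nu)$. Since $B$ is decreasing, we get
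$$(q-2)\operatorname{Var}_\nu y\le a\int u^2|\nabla y|^2\le B(\operatorname{Var}_\nu y).$$
Hence $\operatorname{Var}_\nu y\le v$. Möbius invariance of good pairs gives the general case. ∎

**Lemma 8.** *If $(u,\nu)$ is good and $\int x\,d\nu=0$, then*
$$\int\ell_z^{-s}\,d\nu\le\langle z\rangle^{-\varepsilon_0 s}\qquad\text{for all } z.$$
*In particular $M_s(\nu)=1$.*

*Proof.* Write $z=e\sinh d$ with $|e|=1$ and $d>0$. Put $\ell=\ell_z$ and $C=\cosh d=\langle z\rangle$.

*Step 1: the mean of $\log\ell$.* Let $\varphi(d)=\int\log\ell\,d\nu$. The function
$$y_d=-\partial_d\log\ell=\frac{(e\cdot x)\cosh d-\sinh d}{\cosh d-(e\cdot x)\sinh d}$$
is a coordinate function composed with a Möbius map, and $\partial_d^2\log\ell=1-y_d^2$. By Lemma 7,
$$\varphi''+\varphi'^2=1-\operatorname{Var}_\nu y_d\ge1-v .$$
Thus $(e^\varphi)''\ge(1-v)e^\varphi$. Since $\varphi(0)=\varphi'(0)=0$,
$$\varphi(d)\ge\log\cosh(\sqrt{1-v}\,d)\ge(1-v)\log C. \tag{14}$$
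The last inequality follows by differentiating and using the concavity of $\tanh$.

*Step 2: a Hardy inequality.* We have
$$|\nabla\log\ell|^2=2C\ell^{-1}-1-\ell^{-2}\le(C-1)(1+\ell^{-2}).$$
Hence $\psi=\sqrt{h_z}$ satisfies
$$\frac{P\psi}\psi=\frac{1+\ell^{-2}}2+\frac\omega4|\nabla\log\ell|^2\ge\frac{\omega}{4L}|\nabla\log\ell|^2,\qquad L:=\frac{\omega(C-1)}{2+\omega(C-1)}\in(0,1).$$
Since $\mathcal E[w]\ge\int w^2P\psi/\psi$ for every $w\in H^1$, it follows that
$$\frac{ak^2}4\int w^2|\nabla\log\ell|^2\le L\,\mathcal E[w]. \tag{15}$$

*Step 3: iteration.* Take $\phi=\ell^{-\beta/2}$ with $0<\beta\le k$. By (10), (11), and (15) with $w=u\phi$,
$$\|\phi\|_{L^q(\nu)}^2\le\mathcal E[u\phi]\le\frac{\|\phi\|_{L^2(\nu)}^2}{1-L\beta^2/k^2}.$$
In terms of $\Psi(\beta)=\beta^{-1}\log\int\ell^{-\beta}d\nu$, this says
$$\Psi(q\beta/2)\le\Psi(\beta)-\beta^{-1}\log(1-L\beta^2/k^2).$$
Sum over $\beta=s(2/q)^j$ for $j\ge1$, and expand the logarithms. Since $\Psi(0+)=-\varphi(d)$ and $s\le k$, we obtain
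$$\Psi(s)\le-\varphi(d)+\Sigma,\qquad \Sigma:=\frac s{k^2}\sum_{m\ge1}\frac{L^m}{m\,\big((q/2)^{2m-1}-1\big)}.$$
Because $q/2-1=\lambda/k$,
$$\frac{d\Sigma}{dL}\le\frac s{\lambda k}\Big(1+\frac{\kappa L}{1-L}\Big).$$
Also
$$\frac{dL}{d\log C}=\frac12(1-L)\big(\omega+(2-\omega)L\big).$$
Therefore $\Sigma\le\frac{s\Theta}{2\lambda k}\log C$. With (14), this gives $\Psi(s)\le-\varepsilon_0\log C$. ∎

## 4. Proof of Proposition 6

Let $\Lambda$ be the best constant in
$$\int f^\theta|u|^q\le\Lambda\, M_s(f)^\theta\,\mathcal E[u]^{q/2}. \tag{16}$$
Taking $f=u=1$ shows that $\Lambda\ge1$. We must prove $\Lambda\le 1$.

**Step 1: $\Lambda$ is finite.** We use Adams' trace inequality [1], transferred to the sphere by charts. It states the following for $q>2$: if a measure $m$ gives mass at most $C_1\varrho^{kq}$ to every ball of radius $\varrho$, then $\int|u|^qdm\le C_{n,q}C_1\,\mathcal E[u]^{q/2}$.

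Suppose $M_s(f)\le1$. On the ball of radius $\varrho$ about $e$ we have $\ell_{e/\varrho}\le\varrho$, so the integral of $f$ over this ball is at most $\varrho^s$. By Hölder's inequality and (7), the integral of $f^\theta$ over the ball is at most $C_n\varrho^{s\theta+n(1-\theta)}=C_n\varrho^{kq}$. Hence $\Lambda<\infty$.

**Step 2: a maximizing sequence of good pairs.** By using $\min(f,j)+1/j$, we can choose weights $f_j$, each bounded above and away from zero, such that
$$M_s(f_j)=1,\qquad \Lambda_j:=\sup_{\mathcal E[u]=1}\int f_j^\theta|u|^q\to\Lambda .$$
Since $q<p$, Rellich's theorem gives a maximizer $u_j\ge0$. Put $\nu_j=f_j^\theta u_j^q/\Lambda_j$. The pair $(u_j,\nu_j)$ is good: the identity in (10) is the Euler–Lagrange equation, and the inequality is the maximality of $u_j$.

By Hersch's lemma [13], every probability density on the sphere has a Möbius image with center of mass $0$. By (5) and (7), we may therefore assume $\int x\,d\nu_j=0$. Lemma 8 then gives $M_s(\nu_j)=1$.

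**Step 3: the weight is asymptotically $\nu_j$.** Let $X_j=f_j/\nu_j$ on $\{\nu_j>0\}$. Then $\int X_j\,d\nu_j\le\int f_j\le1$. Applying (16) with the weight $\nu_j$ gives
$$\Lambda_j\int X_j^{-\theta}d\nu_j=\int\nu_j^\theta u_j^q\le\Lambda .$$
Consequently
$$\int\big(X_j^{-\theta}-1+\theta(X_j-1)\big)\,d\nu_j\le\Lambda/\Lambda_j-1\to0 .$$
The integrand is a nonnegative convex function of $X_j$ that vanishes only at $1$. Thus
$$\nu_j\big(|X_j-1|>\eta\big)\to0\qquad\text{for every }\eta>0. \tag{17}$$

**Step 4: second variation.** Pass to a subsequence along which $\nu_j$ converges weakly to a probability measure $\nu$, and $N(u_j)\to N\ge0$. The measure $\nu$ is centered and satisfies the bound in Lemma 8.

Let $A$ be the largest eigenvalue of $\mathbf A=\int x\otimes x\,d\nu$. Let $e$ be a corresponding unit eigenvector, and put $y=e\cdot x$. By Lemma 7, (8), and $\operatorname{tr}\mathbf A=1$,
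$$\frac1{n+1}\le A\le v<\frac1{s+1}.$$

Fix $\beta\in\mathbb R$ and a small $\varepsilon$. Apply (16) to the weight $(1+\varepsilon\beta y)\nu_j$ and the function $(1+\varepsilon y)u_j$. The left side equals
$$\Lambda_j\int X_j^{-\theta}(1+\varepsilon\beta y)^\theta(1+\varepsilon y)^q\,d\nu_j.$$
On the right side, the functions $z\mapsto\int(1+\varepsilon\beta y)\ell_z^{-s}d\nu_j$ converge locally uniformly. By Lemma 8 they decay at infinity uniformly in $j$, so their suprema converge. Letting $j\to\infty$ and using (11), (13) and (17), we obtain
$$\int(1+\varepsilon\beta y)^\theta(1+\varepsilon y)^q\,d\nu\le M_s\big((1+\varepsilon\beta y)\nu\big)^\theta\,\big(1+\varepsilon^2(A+B(A)-N)\big)^{q/2}. \tag{18}$$

As $\tau\to0$, the bound in Lemma 8 forces the maximizers of $z\mapsto\int(1+\tau y)\ell_z^{-s}d\nu$ to tend to $0$. Near $z=0$ this function equals
$$1+\tau sA\,e\cdot z-\frac s2\,z\cdot\big(I-(s+1)\mathbf A\big)z+O(|z|^3+|\tau||z|^2).$$
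The matrix $I-(s+1)\mathbf A$ is positive definite, so
$$M_s\big((1+\tau y)\nu\big)=1+\frac{\tau^2}2\,\frac{sA^2}{1-(s+1)A}+o(\tau^2).$$
Comparing the terms of order $\varepsilon^2$ in (18) gives
$$A\big[q(q-2)+2q\theta\beta-\theta R(A)\beta^2\big]\le q\big(B(A)-N\big),\qquad R(A):=1-\theta+\frac{sA}{1-(s+1)A}.$$
Choose $\beta=q/R(A)$. Then
$$N\le\Gamma(A):=B(A)-(q-2)A-\theta q\,\frac{A}{R(A)}. \tag{19}$$

**Step 5: $\Gamma\le0$ on $[\frac1{n+1},v]$.** At $A=\frac1{n+1}$ we have $B(A)=(p-2)A$. By (7), also $R(A)=kq/(n-s)$ and $\theta q/R(A)=p-q$. So $\Gamma(\frac1{n+1})=0$. At the other endpoint, $\Gamma(v)=-\theta qv/R(v)<0$.

Finally, with $m=s+1-\frac s{1-\theta}$,
$$\frac A{R(A)}=\frac A{1-\theta}-\frac s{(1-\theta)^2}\,\frac{A^2}{1-mA}.$$
On our interval, $A^2/(1-mA)$ has second derivative $2(1-mA)^{-3}>0$. Hence $\Gamma$ is convex there, and the claim follows.

**Step 6: conclusion.** By (19) and Step 5, $N=0$. So $\nabla u_j\to0$ in $L^2$, and therefore $u_j\to1$ in $H^1$. By the triangle inequality, (16), and $\int f_j^\theta\le(\int f_j)^\theta\le1$,
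$$\Lambda_j^{1/q}\le\Big(\int f_j^\theta\Big)^{1/q}+\Lambda^{1/q}\,\mathcal E[u_j-1]^{1/2}\le1+o(1).$$
Thus $\Lambda=1$. ∎

## 5. Proof of Theorem 2

By replacing $u$ with $|u|$, density, and Fatou's lemma, we may assume that $u$ is smooth and positive. We use the admissible pair of Lemma 5(a), and set
$$\lambda=\frac13,\qquad \xi=\frac\omega6,\qquad s=\xi kq,\qquad r=\frac q{1-\theta}=\frac{n-s}{k(1-\xi)},\qquad b=\Big(\frac\xi{1-\xi}\Big)^2 .$$

**Step 1: a fixed point.** For a compactly supported probability measure $\pi$ on $\mathbb R^{n+1}$, define
$$H_\pi=\int h_z^{2\xi}\,d\pi(z),\qquad f_\pi=\big(uH_\pi^{-1/2}\big)^r,\qquad G_\pi(z)=\int f_\pi\ell_z^{-s}.$$
We claim that some $\pi$ is supported on the set of global maximizers of $G_\pi$.

The bounds $\ell_z\le2\langle z\rangle$ and (6), with $m=2k\xi$, give $\min H_\pi\ge c\int H_\pi$ for some $c>0$ independent of $\pi$. By Jensen's inequality and (6),
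$$G_\pi(0)\ge(\min u)^r\Big(\int H_\pi\Big)^{-r/2},\qquad G_\pi(z)\le C_{n,s}(\max u)^r(\min H_\pi)^{-r/2}\langle z\rangle^{-s}.$$
So all maximizers of $G_\pi$ lie in a closed ball $Z$ that does not depend on $\pi$.

The probability measures on $Z$ form a convex, weakly compact set. Assign to each such $\pi$ the set of probability measures supported on the maximizers of $G_\pi$. This correspondence has nonempty convex values. Its graph is closed, because $\pi\mapsto G_\pi|_Z$ is continuous for the uniform norm. The Kakutani–Fan–Glicksberg theorem gives a fixed point, which proves the claim. Fix this $\pi$ and drop the subscript.

**Step 2: the pieces.** Put
$$\chi_z=h_z^\xi H^{-1/2},\qquad u_z=u\chi_z,\qquad w_z=u_z/h_z .$$
Then $\int\chi_z^2\,d\pi(z)=1$ and $w_z^r=f\ell_z^{n-s}$. For $z\in\operatorname{supp}\pi$, identity (7) gives
$$\int f^\theta u_z^q=\int w_z^r\,d\sigma_z=G(z)=M_s(f).$$
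Proposition 6 therefore yields
$$\|w_z\|_{L^r(\sigma_z)}^2\le\mathcal E[u_z]. \tag{20}$$
Here $r>p$, so each piece satisfies a *supercritical* Sobolev inequality with constant $1$.

**Step 3: the cost of localizing.** Since $\int\chi_z^2\,d\pi=1$, we have the localization formula
$$\mathcal E[u]=\int\mathcal E[u_z]\,d\pi-a\iint u_z^2\,|\nabla\log\chi_z|^2\,d\sigma\,d\pi .$$
Fix $x$, and regard $z$ as random with law $\chi_z(x)^2d\pi(z)$. Then $\nabla\log\chi_z$ has mean zero. Up to terms independent of $z$, the vectors $\nabla\log\chi_z$ and $\nabla\log w_z$ equal $\xi\nabla\log h_z$ and $(\xi-1)\nabla\log h_z$. A variance is at most the second moment, so
$$\int\chi_z^2|\nabla\log\chi_z|^2d\pi\le b\int\chi_z^2|\nabla\log w_z|^2d\pi .$$
The equation $Ph_z=h_z^{p-1}$ gives
$$a\int u_z^2|\nabla\log w_z|^2=\mathcal E[u_z]-\|w_z\|^2_{L^2(\sigma_z)}.$$
Combining these facts with (20) and the arithmetic–geometric mean inequality,
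$$\mathcal E[u]\ge\int\Big((1-b)\mathcal E[u_z]+b\|w_z\|_{L^2(\sigma_z)}^2\Big)d\pi\ge\int\|w_z\|_{L^r(\sigma_z)}^{2(1-b)}\,\|w_z\|_{L^2(\sigma_z)}^{2b}\,d\pi. \tag{21}$$

**Step 4: Hölder's inequality.** Define $t_*$ by $1/t_*=(1-b)(1-2/r)$. Then (21) gives
$$\int Vu^2=\iint V\ell_z^2\,w_z^2\,d\sigma_z\,d\pi\le\mathcal E[u]\,\sup_z\|V\ell_z^2\|_{L^{t_*}(\sigma_z)} .$$
We have
$$1-\frac2r=\frac{2(1-\lambda\xi)}{n-s},\qquad \frac sn=\xi\big(\lambda+(1-\lambda)\omega\big),\qquad b\le\frac{\omega^2}{25}.$$
Hence
$$\frac{2t_*}n=\frac1{1-b}\Big(1-\frac{(1-\lambda)\omega\xi}{1-\lambda\xi}\Big)\le\frac{1-\omega^2/9}{1-\omega^2/25}\le1-\frac{16\,\omega^2}{225}=1-\alpha_n .$$
So $t_*\le t$. Since each $\sigma_z$ is a probability measure, (3) follows. The stated equality case is a direct check using $M_{\alpha n}(1)=1$ and (5). ∎

## 6. Proof of Theorem 1

**The inequality.** Normalize $\|u\|_p=1$ and take $V=|u|^{p-2}$. Then $V\ell_z^2=(d\mu_u/d\sigma_z)^{2/n}$, so
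$$\|V\ell_z^2\|_{L^t(\sigma_z)}=\exp\Big(-\frac2nD_\alpha(\sigma_z\|\mu_u)\Big).$$
Theorem 2 now gives (2), for all $0<\alpha\le\alpha_n$.

**Equality.** The infimum in (2) is attained. Indeed, $\ell_z^{-\alpha n}$ is bounded in $L^{1/\alpha}$, and by (6) it tends weakly to $0$ as $|z|\to\infty$.

Suppose equality holds for some $\alpha<\alpha_n$. Let $z$ minimize $D_{\alpha_n}(\sigma_z\|\mu_u)$. Then
$$\delta(u)\le D_\alpha(\sigma_z\|\mu_u)\le D_{\alpha_n}(\sigma_z\|\mu_u)\le\delta(u).$$
The middle inequality is Jensen's, and it is strict unless $d\mu_u/d\sigma_z$ is constant. So $|u|=h_z$. Since $u/h_z\in H^1$ takes only the values $\pm1$, it is constant.

**Sharpness.** Let
$$u=\Big(\frac1K\sum_{i=1}^K h_{z_i}^p\Big)^{1/p}.$$
Then $\|u\|_p=1$. The $\ell^p$ norm on $\mathbb R^K$ is at most the Euclidean norm, and is therefore $1$-Lipschitz. Hence
$$\mathcal E[u]\le K^{-2/p}\sum_i\mathcal E[h_{z_i}]=K^{2/n},$$
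that is, $\delta(u)\le\log K$. On the other hand,
$$\int(d\sigma_z)^\alpha(d\mu_u)^{1-\alpha}\le K^{\alpha-1}\sum_i\int(d\sigma_z)^\alpha(d\sigma_{z_i})^{1-\alpha}.$$
Regard $z$ as the point $(\langle z\rangle,z)$ of hyperbolic space, on which the Möbius group acts by isometries. Each integral in the sum is at most $1$. By Möbius invariance and (6), it tends to $0$ as the distance from $z$ to $z_i$ tends to infinity.

Let the mutual distances of the $z_i$ tend to infinity. Every $z$ is then far from all but at most one of them, so
$$\inf_zD_\alpha(\sigma_z\|\mu_u)\ge\log K-o(1).$$
By (2), both sides of (2) tend to $\log K$. ∎

## 7. Proof of Theorem 3

Let $(\lambda,k)$ be admissible. Then $\theta=(p-q)/(p-1)$. Put
$$c=\frac\theta q=\frac{2(1-\lambda)(n-2)}{(n+2)(n-2+2\lambda)}.$$
Primes denote conjugate exponents. Since $(1-c)q'=p'$, Hölder's inequality and Proposition 6 give, for $f\ge0$ and $w\in H^1$,
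$$\int fw\le\Big(\int f^\theta|w|^q\Big)^{1/q}\|f\|_{p'}^{1-c}\le M_k(f)^c\,\|f\|_{p'}^{1-c}\,\mathcal E[w]^{1/2}. \tag{22}$$

**Nonnegative functions.** We dualize (22), in the spirit of Carlen [4]. Let $u\ge0$ with $\|u\|_p=1$, and put $f=u^{p-1}$ and $w=P^{-1}f$. The supremum $M=M_k(f)=\sup_z\mathcal E(w,h_z)$ is attained at some bubble $h$, because $h_z\rightharpoonup0$ as $|z|\to\infty$. By (22),
$$\mathcal E[w]\le M^{2c}\le1-c+cM^2 .$$
Decompose $\mathcal E$-orthogonally $w=Mh+w_\perp$ and $u=mh+u_\perp$. The last inequality says that $M^2+\mathcal E[w_\perp]/(1-c)\le1$. By Cauchy–Schwarz,
$$1=\mathcal E(u,w)^2=\big(mM+\mathcal E(u_\perp,w_\perp)\big)^2\le m^2+(1-c)\mathcal E[u_\perp]=\mathcal E[u]-c\,\mathcal E[u_\perp].$$
Hence $c_{BE}^+\ge c$.

Lemma 5(b) gives $c=\frac{4(n-2)}{(n+2)(5n-4)}$. This exceeds $\frac1{2(n+4)}\ge U_n/8$, because $3n^2+10n-56>0$. Lemma 5(c) gives
$$\liminf n\,c_{BE}^+\ge2\Big(1-\frac{25}{48}\Big)=\frac{23}{24}.$$

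**Sign-changing functions.** We adapt the reduction in [5]. Let $\|u\|_p=1$, and assume $m:=\|u_-\|_p^p\le1/2$. Put $c_2=2-2^{2/p}\in(0,1)$. The function $(1-(1-m)^{2/p})/m^{2/p}$ is increasing in $m$, so
$$\|u_+\|_p^2+\|u_-\|_p^2-1\ge c_2\|u_-\|_p^2.$$
Using the Sobolev inequality for $u_-$, we get
$$\mathcal E[u]-1\ge c_{BE}^+\operatorname{dist}(u_+)^2+\mathcal E[u_-]-(1-c_2)\|u_-\|_p^2\ge c_{BE}^+\operatorname{dist}(u_+)^2+c_2\,\mathcal E[u_-].$$
Since $\operatorname{dist}(u)\le\operatorname{dist}(u_+)+\mathcal E[u_-]^{1/2}$, Cauchy–Schwarz gives
$$\frac1{c_{BE}}\le\frac1{c_{BE}^+}+\frac1{c_2}.$$
The remaining claims follow from $c_2\ge U_n$ and $nc_2\to4\log2$. ∎

## 8. Proof of Corollary 4

We may assume $F\ge0$. Under approximation in $H^1(\gamma)$, the entropy is lower semicontinuous by Fatou's lemma. The right side of (4) is continuous by Hölder's inequality. So we may also assume that $F$ is smooth, positive, and constant outside a compact set.

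For large $n$, apply Theorem 1 to $u_n(x)=F(\sqrt n\,x_1,\dots,\sqrt n\,x_d)$. Jensen's inequality gives
$$\frac n2\log\frac{\|u_n\|_p^2}{\|u_n\|_2^2}\ge\int\frac{u_n^2}{\|u_n\|_2^2}\log\frac{u_n^2}{\|u_n\|_2^2}.$$
The law of $\sqrt n\,(x_1,\dots,x_{d+1})$ converges to the standard Gaussian, and $an^2/2\to2$. Hence $\limsup\delta(u_n)$ is at most the left side of (4).

Let $z_n$ attain the infimum in (2). Since $F$ is bounded above and away from zero, comparison with $z=0$ shows that $\int\ell_{z_n}^{-\alpha n}$ is bounded away from zero. The pair $(1,\sigma)$ is good, by the Sobolev inequality. Lemma 8, with $\lambda=3/5$ and $s=\alpha n$, and Lemma 5(c) then show that $\sqrt n\,|z_n|$ is bounded.

After rotating the last $n+1-d$ coordinates and passing to a subsequence, we may assume that $z_n\in\mathbb R^{d+1}\times\{0\}$ and $\sqrt n\,z_n\to(m,m')\in\mathbb R^d\times\mathbb R$. In the variables $(y,y')=\sqrt n\,(x_1,\dots,x_{d+1})$,
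$$\ell_{z_n}^{-\alpha n}\to\exp\Big(\alpha\big(m\cdot y+m'y'-\tfrac12|m|^2-\tfrac12m'^2\big)\Big)$$
locally uniformly. These functions are uniformly integrable, because $\int\ell_{z_n}^{-n}=1$. Therefore
$$D_\alpha(\sigma_{z_n}\|\mu_{u_n})\to D_\alpha(\gamma_m\|F^2\gamma)+\frac\alpha2m'^2,$$
which proves (4).

For sharpness, take $F^2\gamma=K^{-1}\sum_{i=1}^K\gamma_{m_i}$. Convexity of the Fisher information and the bounds $F^2\ge K^{-1}d\gamma_{m_i}/d\gamma$ show that the left side of (4) is at most $\log K$. As in Section 6, the right side is at least $\log K-o(1)$ when the points $m_i$ separate. ∎
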